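\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rk}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\mathscr{O}}
\newcommand{\well}{\mathscr{W}}
\newcommand{\Rev}{\mathsf{R}}
\newcommand{\nor}{\mathsf{n}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\st}{\mathsf{s}}
\newcommand{\tst}{\mathrm{TST}}
\newcommand{\kr}{\mathrm{Kr}}
\newcommand{\one}{\mathbf{1}}
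\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\bar}{\overline}

\title[Sharp exit rates for Langevin dynamics]{Sharp exit rates from a metastable state for Langevin dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Langevin dynamics, exit problem, Eyring--Kramers law, transition state theory, quasistationary distribution}
\subjclass[2020]{60J60, 60J70, 60G15, 82C31}

\begin{document}

\begin{abstract}
Kinetic Monte Carlo and accelerated dynamics methods describe the exit of a molecular system from a metastable state by attaching one rate to each saddle point on the boundary of the state. Sharp formulas for these rates have been proved for overdamped diffusions. We obtain them for the Langevin dynamics, at fixed friction and low temperature.

We first show that, up to an exponentially small relative error, the exit law is the equilibrium flux through the boundary weighted by the survival probability of a short reversed trajectory. The potential is arbitrary inside the well, and the boundary may have corners. We then compute the rates. At a saddle point, the rate is the Kramers rate multiplied by an exponential moment of the supremum of an explicit Gaussian process. For a basin of attraction this factor increases strictly from $1$ to $2$ with the friction, and none of the three classical prefactors is the correct one. The formula holds at saddle points of any height, provided that the noiseless trajectory descending from the saddle point falls into the well without leaving the state. If this trajectory leaves the closure of the state, then the rate is exponentially smaller than the Arrhenius law predicts.
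\end{abstract}

\maketitle

\section{Introduction}

\subsection{Metastability and the exit event for the Langevin dynamics}

A molecular system with potential energy $V:\R^d\to\R$, in contact with a heat bath at temperature $\eps>0$, is usually simulated with the \emph{Langevin dynamics}
\begin{equation}\label{eq:Langevin}
  \left\{\begin{aligned}
    \dd q_t &= p_t\,\dd t,\\
    \dd p_t &= -\nabla V(q_t)\,\dd t-\gamma p_t\,\dd t+\sqrt{2\gamma\eps}\,\dd W_t.
  \end{aligned}\right.
\end{equation}
Here $\gamma>0$ is the friction and $W$ is a Brownian motion in $\R^d$. We write $X_t=(q_t,p_t)$ and $H(q,p)=V(q)+|p|^2/2$. A \emph{state} is an open set $\dom\subset\R^d$ of positions, most often the basin of attraction of a local minimum $m$ of $V$ for the gradient flow. The \emph{exit event} is the pair $(\tau,X_\tau)$, where
\begin{equation*}
  \tau:=\inf\{t>0:q_t\notin\dom\}.
\end{equation*}

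For small $\eps$, the process reaches a local equilibrium in $\dom\times\R^d$ long before it exits. This equilibrium is the \emph{quasistationary distribution} $\nu$. When $X_0\sim\nu$, the time $\tau$ is exponentially distributed, with some parameter $\lambda$, and is independent of $X_\tau$. The exit event is therefore completely described by the \emph{exit rates}
\begin{equation}\label{eq:k}
  k(S):=\lambda\,\Pr_\nu(X_\tau\in S),\qquad S\subset\partial\dom\times\R^d.
\end{equation}
Kinetic Monte Carlo models~\cite{Vot07} and temperature accelerated dynamics~\cite{SorVot00} rest on a closed formula for the rate $k_z$ of exit through a neighbourhood of each saddle point $z\in\partial\dom$, including those which are not the lowest.

Three formulas are in use. Let $-\omega^2$ be the negative eigenvalue of $\nabla^2V(z)$. Harmonic \emph{transition state theory}~\cite{Vin57} counts every outward crossing of $\partial\dom$ at equilibrium, and gives
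\begin{equation}\label{eq:TST-intro}
  k_z^\tst\sim\frac{\omega}{2\pi}\sqrt{\frac{\det\nabla^2V(m)}{|\det\nabla^2V(z)|}}\;\ee^{-(V(z)-V(m))/\eps}.
\end{equation}
The \emph{Kramers rate}~\cite{Kra40,HanTalBor90} only counts passages from one side of the barrier to the other:
\begin{equation}\label{eq:Kr-intro}
  k_z^\kr\sim\kappa\,k_z^\tst,\qquad \kappa:=\sqrt{1+\frac{\gamma^2}{4\omega^2}}-\frac{\gamma}{2\omega}\in(0,1).
\end{equation}
The third candidate is $2k_z^\kr$, on the grounds that a particle which reaches the top of the barrier falls back half of the time. For the overdamped Langevin dynamics, this factor $2$ is a theorem~\cite{LelLePNec}. The purpose of this article is to find the rates for~\eqref{eq:Langevin}.

\subsection{The equilibrium flux and the main contributions of the article}

Leli\`evre, Ramil and Reygner~\cite{LelRamRey:hill} proved that the successive exit points of~\eqref{eq:Langevin} from a smooth set form a Markov chain whose invariant law $\pi^+$ is proportional to the \emph{equilibrium flux}
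\begin{equation}\label{eq:J}
  J(\dd q\,\dd p):=[p\cdot\nor(q)]_+\,\ee^{-H(q,p)/\eps}\,\sigma(\dd q)\,\dd p,
\end{equation}
where $\nor$ is the outward normal and $\sigma$ the surface measure. Through the Hill relation, this reduces mean transition times to the probability of a rare event, which then has to be simulated. We start from the same measure, but we run the dynamics \emph{backward} from it. The event to be estimated is then typically not rare, and its probability can be computed.

Our first main result, Theorem~\ref{theo:flux}, states that $k$ is the normalised equilibrium flux, weighted by the probability that the trajectory started with reversed velocity falls into the well before leaving $\dom$. It also states that the exit event is the same from $\nu$ and from any point of the well. The errors are exponentially small in \emph{relative} terms, so that the theorem applies to exponentially unlikely exits. No nondegeneracy is required inside the well, which may contain any number of local minima.

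Our second main result, Theorem~\ref{theo:rates}, gives the rates. For a basin of attraction it reads as follows. Follow the noiseless dynamics from the saddle point $z$ into $\dom$. If this \emph{descending orbit} falls into the well without leaving $\dom$, then
\begin{equation}\label{eq:main-intro}
  k_z\sim\chi(\kappa)\,k_z^\kr,\qquad \chi(\kappa):=\Exp\left[\exp\left(\Big(\sup_{s\in\R}\frac{N_\kappa(s)}{2\cosh s}\Big)^2\right)\right],
\end{equation}
where $N_\kappa$ is the continuous centred stationary Gaussian process with covariance
\begin{equation}\label{eq:cov}
  \Exp[N_\kappa(0)N_\kappa(s)]=\ee^{-|s|}-\kappa^2\ee^{-|s|/\kappa^2}.
\end{equation}
We have $1<\chi(\kappa)<\min(2,1/\kappa)$, so each of the three classical prefactors is wrong at every friction. They are recovered as limits: $\chi$ increases from $1$ to $2$ as $\gamma$ goes from $0$ to $+\infty$.

If instead the descending orbit leaves $\bar\dom$, then $k_z$ is exponentially smaller than~\eqref{eq:TST-intro}, and the activation energy is no longer the height of the saddle point. The lowest saddle points always fall in the first case, and for a Morse--Smale potential so do all the others at large friction. The second case already occurs in dimension one.

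We also treat boundaries which cross the saddle point obliquely, and boundaries whose lowest points are not critical points of $V$. In the latter situation transition state theory turns out to be asymptotically exact at every friction, and the exit law is within $O(\eps)$ of the measure $\pi^+$ of~\cite{LelRamRey:hill} in total variation.

\subsection{Relation with earlier works}

Large deviation theory~\cite{FreWen12} gives exit times and exit probabilities on the logarithmic scale. For the overdamped dynamics, the sharp total exit rate was obtained in~\cite{HelNie06,LePNec21}. Sharp rates for the individual exit channels are due to Di Ges\`u, Leli\`evre, Le Peutrec and Nectoux~\cite{DiGLelLePNec19} when the boundary contains no critical point, and to Leli\`evre, Le Peutrec and Nectoux~\cite{LelLePNec} for smoothed basins of attraction. These two works ask the same question as ours. They rely on the Witten Laplacian, and they treat the higher channels under conditions on Agmon distances and barrier heights. Sharp exit times for nonreversible elliptic diffusions are derived in~\cite{LePMicNec:1,LePMicNec:2}.

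For the Langevin dynamics, the sharp results that we know of concern the process on the whole space. The small eigenvalues of the generator were computed in~\cite{HerHitSjo11,BonLePMic}. Lee, Ramil and Seo~\cite{LeeRamSeo} proved that the mean time needed to go from one minimum of a double well to a neighbourhood of the other is equivalent to $1/k_z^\kr$, and the underlying potential theory is developed further in~\cite{Ram26}. For the process absorbed outside $\dom\times\R^d$, the theory at fixed temperature is established in~\cite{Nie18,LelRamRey:kfp,LelRamRey:qsd,GuiNecWu24}. In particular, \cite{LelRamRey:qsd} expresses the exit law from a $C^2$ domain through the boundary values of the quasistationary density. We are not aware of earlier sharp low temperature asymptotics for the rates~\eqref{eq:k}, nor of an earlier occurrence of the formula~\eqref{eq:main-intro}.

Several ideas in our proofs come from elsewhere. Correcting the equilibrium flux with short trajectories launched from the dividing surface is a classical numerical device~\cite{And73,Cha78}. Theorem~\ref{theo:flux} relies on a multiplicative version of exponential levelling~\cite{Day82}. We prove it by combining Moser's logarithmic estimate~\cite{Mos61} (see~\cite{GueImb23} for kinetic equations), a cutoff which is a function of the energy, and the coupling by change of measure of~\cite{GuiWan12}. Finally, $\chi$ is a constant of the same nature as those of Pickands and Piterbarg in the theory of Gaussian extremes~\cite{Pit96}.

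\subsection{Organisation of the article}

Section~\ref{s:main} contains the assumptions and the statements. Section~\ref{s:prelim} collects trajectorial estimates and an exact formula for the exit law. Theorem~\ref{theo:flux} is proved in Section~\ref{s:flux}. In Section~\ref{s:rates} we prove Theorem~\ref{theo:rates}, up to the evaluation of two integrals for a linear model, which is carried out in Section~\ref{s:linear}. Appendix~\ref{app:qsd} constructs the quasistationary distribution without any regularity of the boundary, and Appendix~\ref{app:basin} deals with basins of attraction.

\section{Setting and statement of the main results}\label{s:main}

\subsection{Basic notation}

The friction $\gamma>0$ is fixed. The letters $c,C$ stand for positive constants which do not depend on $\eps$ and may change from line to line. Estimates involving $\eps$ are meant for $\eps$ small enough.

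Points of the phase space are written $x=(q,p)$, and $\Rev(q,p):=(q,-p)$. The unnormalised Gibbs measure is $\mu(\dd x):=\ee^{-H(x)/\eps}\dd x$. We denote by $(\Phi_t)_{t\in\R}$ the flow of~\eqref{eq:Langevin} with $\eps=0$. Along this flow $\dd H/\dd t=-\gamma|p|^2$, so $H$ is strictly decreasing along nonconstant orbits. We set
\begin{equation*}
  D:=\dom\times\R^d,\qquad Z:=\mu(D),\qquad P_tf(x):=\Exp_x[f(X_t)],\qquad P^D_tf(x):=\Exp_x[f(X_t);t<\tau].
\end{equation*}
Since $\tau$ is an infimum over positive times, the last definition is meaningful for all $x\in\bar D$.

\subsection{Assumptions on the potential and the metastable set}

The potential $V$ is $C^\infty$. We set
\begin{equation*}
  V_*:=\min_{\partial\dom}V,\qquad \well:=\{q\in\dom:V(q)<V_*\},
\end{equation*}
call $\well$ the \emph{well}, and make the following assumptions.
\begin{enumerate}[label=(A\arabic*),ref=A\arabic*]
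  \item\label{ass:A1} The set $\dom$ is open, bounded and connected, and $\well$ is nonempty and connected.
  \item\label{ass:A2} The critical points of $V$ which lie in $\bar\dom\setminus\well$ are isolated, and none of them is a local minimum of $V$.
\end{enumerate}
Our statements only involve $V$ in a neighbourhood of $\bar\dom$, so we may and do assume that $V(q)=|q|^2$ outside a large ball.

By~(\ref{ass:A2}), the critical points of $V$ in $\well$ form a compact subset of $\well$. We fix a level $a<V_*$ which is larger than all the corresponding critical values, and define
\begin{equation*}
  K_a:=\{x\in D:H(x)\le a\},\qquad \tau_a:=\inf\{t\ge0:X_t\in K_a\},\qquad h(x):=\Pr_x(\tau_a<\tau).
\end{equation*}
The set $K_a$ is a compact subset of $D$, positively invariant under $\Phi$. Every $x\in D$ with $H(x)<V_*$ belongs to $K_a$ for a suitable $a$.

No global regularity of $\partial\dom$ is assumed. We denote by $\Sigma$ the set of points of $\partial\dom$ which admit a \emph{chart} $(U,g)$, that is, an open neighbourhood $U$ and a function $g\in C^2(\R^d)$ such that $\nabla g\ne0$ on $U$ and $\dom\cap U=\{g<0\}\cap U$. On $\Sigma$ we have $\nor=\nabla g/|\nabla g|$. As in~\cite{LelRamRey:hill}, the sets $\Gamma^+$, $\Gamma^-$ and $\Gamma^0$ consist of the points of $\Sigma\times\R^d$ where $p\cdot\nor(q)$ is positive, negative and zero. The formula~\eqref{eq:J} defines a measure $J$ carried by $\Gamma^+$, and the rate of transition state theory is
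\begin{equation*}
  k^\tst(S):=J(S)/Z.
\end{equation*}

\subsection{The exit event and the equilibrium flux}

A probability measure $\nu$ on $D$ is \emph{quasistationary} if $\Pr_\nu(X_t\in\cdot\,|\,t<\tau)=\nu$ for all $t>0$. The next statement is known for $C^2$ domains~\cite{LelRamRey:qsd}. A proof in our setting is given in Appendix~\ref{app:qsd}.

\begin{prop}[Quasistationary distribution]\label{prop:qsd}
  There exist $\lambda>0$ and a Borel function $\varphi:\bar D\to[0,1]$, positive on $D$ and with supremum $1$, such that $P^D_t\varphi=\ee^{-\lambda t}\varphi$ for all $t>0$. The probability measure $\nu$ on $D$ proportional to $(\varphi\circ\Rev)\mu$ is the unique quasistationary distribution, and $\Pr_\nu(\tau>t)=\ee^{-\lambda t}$.
\end{prop}

The Markov property then shows that $\tau$ and $X_\tau$ are independent under $\Pr_\nu$. We define the measure $k$ by~\eqref{eq:k}; its total mass is $\lambda$.

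\begin{theo}[The exit event]\label{theo:flux}
  Let Assumptions~(\ref{ass:A1}--\ref{ass:A2}) hold and set $\theta:=\ee^{-1/\eps^2}$. There exists $c>0$ such that the following estimates hold as $\eps\to0$.
  \begin{enumerate}[label=(\roman*),ref=\roman*]
    \item\label{it:flux:1} The measure $k$ does not charge $\Gamma^-\cup\Gamma^0$. Uniformly over the Borel sets $S\subset\Gamma^+$ with $J(S)<+\infty$,
    \begin{equation*}
      k(S)=\frac{1+O(\ee^{-c/\eps})}{Z}\int_Sh(\Rev x)\,J(\dd x)+O(\theta)\,k^\tst(S).
    \end{equation*}
    \item\label{it:flux:2} For each $v\in\R$, we have $k(\{H\ge v\})=O(\ee^{-v/\eps}/Z)$.
    \item\label{it:flux:3} Uniformly over $x\in K_a$, $s\in[0,1]$ and the Borel sets $S\subset\partial\dom\times\R^d$,
    \begin{equation*}
      \Exp_x\big[\ee^{-s\lambda\tau};X_\tau\in S\big]=\frac{1+O(\ee^{-c/\eps})}{1+s}\,\frac{k(S)}{\lambda}+O(\theta),\qquad \Exp_x[\tau]=\frac{1+O(\ee^{-c/\eps})}{\lambda}.
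    \end{equation*}
  \end{enumerate}
\end{theo}

The remainder $\theta$ is negligible with respect to $\ee^{-C/\eps}$ for every $C$. By~\eqref{it:flux:3}, the rates computed below therefore describe the exit from any point of $K_a$, including the exit through unlikely channels.

\subsection{The exit rates}

\subsubsection{Gates}

A \emph{gate} is a point $z\in\Sigma$ at which $V|_\Sigma$ has a local minimum with positive definite Hessian, and which is of one of the following two types. We write $x_z:=(z,0)$.

At a \emph{slope gate}, $\nabla V(z)\ne0$. Its \emph{descending orbit} is $(\Phi_t(x_z))_{t>0}$.

At a \emph{saddle gate}, $z$ is a nondegenerate critical point of $V$. By~(\ref{ass:A2}) its index is one. Let $-\omega^2,\omega_2^2,\ldots,\omega_d^2$ be the eigenvalues of $\nabla^2V(z)$, with $\omega,\omega_j>0$ and orthonormal eigenvectors $e_1,\ldots,e_d$, and let $n_j:=\nor(z)\cdot e_j$. The vector $e_1$ is not tangent to $\Sigma$, and we orient it so that $n_1>0$. The equilibrium $x_z$ of $\Phi$ is hyperbolic. Its only unstable eigenvalue is
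\begin{equation*}
  \alpha:=\sqrt{\omega^2+\gamma^2/4}-\gamma/2=\kappa\omega,
\end{equation*}
with eigenvector $(e_1,\alpha e_1)$. The unstable manifold consists of $x_z$ and two orbits $\zeta^\pm$, which leave $x_z$ in the directions $\pm(e_1,\alpha e_1)$. The orbit $\zeta^+$ starts outside $\bar D$. The orbit $\zeta^-$ starts in $D$, and it is the \emph{descending orbit} of the gate.

\begin{defi}[Open and shadowed gates]
  A gate is \emph{open} if its descending orbit is contained in $D$ and meets $\{H<V_*\}$. It is \emph{shadowed} if its descending orbit is not contained in $\bar D$.
\end{defi}

By LaSalle's principle and the choice of $a$, the descending orbit of an open gate eventually enters $\{H<a\}$. A gate is neither open nor shadowed only in two borderline cases, which we do not treat: the orbit touches $\partial D$ without leaving $\bar D$, or it converges to a critical point which is not a local minimum and lies outside the well.

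For a gate $z$, we fix a small radius $r>0$, independent of $\eps$, and set
\begin{equation*}
  \Sigma_z:=\partial\dom\cap\mathrm{B}(z,r),\qquad k_z:=k(\Sigma_z\times\R^d),\qquad k_z^\tst:=k^\tst(\Sigma_z\times\R^d).
\end{equation*}
Precisely, $r$ is so small that $\bar{\mathrm{B}}(z,r)$ lies in a chart, $\Sigma_z$ is a Lipschitz graph over the tangent space at $z$, and $V(q)-V(z)\ge c|q-z|^2$ on $\Sigma_z$. For a saddle gate we also require that the position along $\zeta^+$ (resp.\ $\zeta^-$) reaches distance $2r$ from $z$, and stays outside $\bar\dom$ (resp.\ in $\dom$) until then. The Laplace method gives
\begin{equation*}
  k_z^\tst\sim\frac{(2\pi\eps)^d\,\ee^{-V(z)/\eps}}{2\pi Z\sqrt{\det\nabla^2(V|_\Sigma)(z)}},
\end{equation*}
where the determinant is $1$ if $d=1$. For a saddle gate we define
\begin{equation*}
  k_z^\kr:=\frac{\alpha\,(2\pi\eps)^d\,\ee^{-V(z)/\eps}}{2\pi Z\sqrt{|\det\nabla^2V(z)|}}.
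\end{equation*}
If $V$ has a unique and nondegenerate global minimum $m$ in $\dom$, then
\begin{equation*}
  Z\sim\frac{(2\pi\eps)^d\,\ee^{-V(m)/\eps}}{\sqrt{\det\nabla^2V(m)}},
\end{equation*}
and for $\nor(z)=e_1$ we recover~\eqref{eq:TST-intro} and~\eqref{eq:Kr-intro}.

\subsubsection{Main result}

Let $z$ be a saddle gate. Let $N_\kappa$ have the covariance~\eqref{eq:cov}, and for $j\ge2$ let $Q_j$ be the stationary solution to $\ddot Q_j+\gamma\dot Q_j+\omega_j^2Q_j=\sqrt{2\gamma}\,\dot W^j$, all these processes being independent. We set
\begin{equation}\label{eq:chi}
  \begin{gathered}
  N(s):=N_\kappa(s)+\sqrt{\alpha^2+\omega^2}\,\sum_{j=2}^d\frac{n_j}{n_1}Q_j(s/\alpha),\\
  M(N):=\sup_{s\in\R}\frac{N(s)}{2\cosh s},\qquad \chi_z:=\Exp\big[\ee^{M(N)^2}\big].
  \end{gathered}
\end{equation}
When $\nor(z)=e_1$, this is the constant $\chi(\kappa)$ of~\eqref{eq:main-intro}. We say that an exit through $\Sigma_z$ is \emph{successful} if the position lies outside $\bar\dom$ at the first time after $\tau$ at which it leaves $\mathrm{B}(z,r)$.

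\begin{theo}[Exit rates]\label{theo:rates}
  Let Assumptions~(\ref{ass:A1}--\ref{ass:A2}) hold, and let $z$ be a gate, of any height $V(z)\ge V_*$. The following estimates hold as $\eps\to0$.
  \begin{enumerate}[label=(\roman*),ref=\roman*]
    \item\label{it:rates:1} If $z$ is an open saddle gate, then $\chi_z<+\infty$ and
    \begin{equation*}
      k_z=(1+o(1))\,\chi_z\,k_z^\kr.
    \end{equation*}
    Moreover, under $\Pr_\nu(\cdot\,|\,q_\tau\in\Sigma_z)$, the probability that the exit is successful converges to $1/\chi_z$.
    \item\label{it:rates:2} If $z$ is an open slope gate, then $k_z=(1+O(\eps))\,k_z^\tst$.
    \item\label{it:rates:3} If $z$ is a shadowed gate, then $k_z\le\ee^{-c/\eps}\,k_z^\tst$ for some $c>0$.
  \end{enumerate}
\end{theo}

Thus the Kramers rate is the rate of successful exits. By Theorem~\ref{theo:flux}~\eqref{it:flux:2}, the three estimates on $k_z$ are unchanged if one adds to $\Sigma_z$ any Borel subset of $\partial\dom$ on which $\inf V>V(z)$.

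\begin{cor}[Mean exit time and exit law]\label{cor:total}
  Let Assumptions~(\ref{ass:A1}--\ref{ass:A2}) hold, and let $\mathcal{Z}$ be the set of global minimisers of $V$ on $\partial\dom$. The following estimates are uniform in $x\in K_a$.
  \begin{enumerate}[label=(\roman*),ref=\roman*]
    \item\label{it:cor:1} If each $z\in\mathcal{Z}$ is a saddle gate, or a slope gate with $\partial_\nor V(z)>0$, then these gates are open and
    \begin{equation*}
      \frac{1}{\Exp_x[\tau]}\sim\lambda\sim\sum_{z\in\mathcal{Z},\,\nabla V(z)=0}\chi_z\,k_z^\kr+\sum_{z\in\mathcal{Z},\,\nabla V(z)\ne0}k_z^\tst.
    \end{equation*}
    \item\label{it:cor:2} If $\Sigma=\partial\dom$ and $\partial_\nor V>0$ on $\mathcal{Z}$, then, without any nondegeneracy assumption and with $\pi^+:=J/J(\Gamma^+)$,
    \begin{equation*}
      \Exp_x[\tau]=(1+O(\eps))\frac{Z}{J(\Gamma^+)},\qquad \big\|\Pr_x(X_\tau\in\cdot)-\pi^+\big\|_{\mathrm{TV}}=O(\eps).
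    \end{equation*}
  \end{enumerate}
\end{cor}

\subsubsection{The prefactor}

\begin{prop}[Properties of $\chi$]\label{prop:chi}
  The function $\chi$ is strictly decreasing on $(0,1)$, and
  \begin{equation*}
    1<\chi(\kappa)<\min(2,1/\kappa),\qquad \lim_{\kappa\to0}\chi(\kappa)=2,\qquad\lim_{\kappa\to1}\chi(\kappa)=1.
  \end{equation*}
  For any saddle gate, $\chi_z\ge\chi(\kappa)$, with equality if and only if $\nor(z)=e_1$.
\end{prop}

Recall that $\kappa$ decreases from $1$ to $0$ as $\gamma$ increases. The last assertion says that, among the boundaries which pass through $z$, those which are orthogonal to the unstable direction give the smallest prefactor.

\begin{rk}[An explicit value]
  If $\gamma=2\omega/\sqrt3$, then $\kappa^2=1/3$, and one may take $N_\kappa(s)=\sqrt2\,\ee^{-3s}\int_0^{\ee^{2s}}B_u\,\dd u$ for a Brownian motion $B$. Burkhardt~\cite{Bur08} found that, for $v,f>0$, the process $vt+ft^2/2+\int_0^tB_u\,\dd u$ stays positive for all $t>0$ with probability $\operatorname{erf}(\sqrt{3fv})$. According to this formula, $M(N_\kappa)$ is the absolute value of a centred Gaussian variable with variance $1/6$, so that $\chi=\sqrt{3/2}$ and $\kappa\chi=1/\sqrt2$. This remark is not used below.
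\end{rk}

\subsubsection{Basins of attraction}

\begin{prop}[Basins of attraction]\label{prop:basin}
  Let $\mathscr{A}$ be the basin of attraction of a local minimum $m$ for the flow $\dot q=-\nabla V(q)$. Assume that $\mathscr{A}$ is bounded and that the critical points of $V$ in $\bar{\mathscr{A}}$ are nondegenerate. Let $\dom$ be the interior of $\bar{\mathscr{A}}$.
  \begin{enumerate}[label=(\roman*),ref=\roman*]
    \item Assumptions~(\ref{ass:A1}--\ref{ass:A2}) hold, and every local minimiser $z$ of $V|_{\partial\dom}$ is a saddle gate with $\nor(z)=e_1$.
    \item If the gradient line which leaves $z$ into $\dom$ converges to $m$, then $z$ is open for all sufficiently large $\gamma$.
  \end{enumerate}
\end{prop}

The condition in the second point holds if $\dom=\mathscr{A}$, or if the gradient flow is Morse--Smale.

\begin{rk}[A shadowed gate]
  Let $d=1$ and let $\dom=(z_1,z_2)$ be the basin of $m$, with $V(z_1)<V(z_2)$. As long as it moves to the left in $\dom$, the orbit descending from $z_2$ loses the energy $\gamma\int|p|\,|\dd q|$. Hence it crosses $z_1$ with nonzero speed, and $z_2$ is shadowed, as soon as
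  \begin{equation*}
    \gamma\,(z_2-z_1)\sqrt{2(V(z_2)-V(m))}<V(z_2)-V(z_1).
  \end{equation*}
  In words, the cheapest way to climb to $z_2$ is to take a run-up from beyond $z_1$, and absorption forbids it.
\end{rk}

\subsubsection{Practical use}

Let $\pi_z$ be the normalised restriction of $J$ to $\Sigma_z\times\R^d$, which can be sampled as explained in~\cite{LelRamRey:hill}. Draw $x\sim\pi_z$, run~\eqref{eq:Langevin} from $\Rev x$ until time $\tau\wedge\tau_a$, and accept $x$ if $\tau_a<\tau$. For an open gate, Theorem~\ref{theo:flux} shows that, up to exponentially small errors, an accepted point has the law of $X_\tau$ given $q_\tau\in\Sigma_z$, and the acceptance probability is $k_z/k_z^\tst$. By Theorem~\ref{theo:rates} this probability has a positive limit, and by Lemma~\ref{lem:trap} below a trial has mean duration $\ee^{o(1/\eps)}$. Once the static quantity $k_z^\tst$ is known, no rare trajectory has to be simulated.

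\section{Preliminary estimates and the flux formula}\label{s:prelim}

\subsection{Trajectorial estimates}

The noise in~\eqref{eq:Langevin} is additive and the drift is Lipschitz continuous. The equation can therefore be solved path by path, and $X$ depends continuously on $(X_0,\sqrt\eps\,W)$ for locally uniform convergence. By the Gronwall lemma, for all $s\ge0$ and $T>0$,
\begin{equation}\label{eq:gronwall}
  \sup_{t\le T}|X_{s+t}-\Phi_t(X_s)|\le C_T\sqrt\eps\,\sup_{t\le T}|W_{s+t}-W_s|.
\end{equation}
In particular, for each compact set $K\subset D$ there exists $t_K>0$ such that
\begin{equation}\label{eq:short}
  \Pr_x(\tau\le t)\le C\ee^{-c/(\eps t)},\qquad x\in K,\quad 0<t\le t_K.
\end{equation}
The force is bounded on $\bar\dom$, so that $q_1-q_0=\gamma^{-1}(1-\ee^{-\gamma})p_0+O(1+\sqrt\eps\sup_{t\le1}|W_t|)$ on $\{\tau>1\}$. As $\dom$ is bounded, it follows that, uniformly for bounded $\eps$,
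\begin{equation}\label{eq:fast}
  \lim_{|p|\to+\infty}\,\sup_{q\in\bar\dom}\Pr_{(q,p)}(\tau>1)=0.
\end{equation}

\begin{lem}[Energy bound at equilibrium]\label{lem:energy}
  For each $v\in\R$, we have $\Pr_\mu(\sup_{t\le1}H(X_t)\ge v)=O(\ee^{-v/\eps})$.
\end{lem}
\begin{proof}
  The generator of~\eqref{eq:Langevin} is
  \begin{equation*}
    \mathcal{L}=\mathcal{T}+\gamma(\eps\Delta_p-p\cdot\nabla_p),\qquad \mathcal{T}:=p\cdot\nabla_q-\nabla V\cdot\nabla_p,
  \end{equation*}
  and $\mathcal{L}\ee^{H/\eps}=\gamma d\,\ee^{H/\eps}$. Hence $\ee^{H(X_t)/\eps-\gamma dt}$ is a supermartingale, and $\Pr_x(\sup_{t\le1}H(X_t)\ge v)\le\ee^{\gamma d}\ee^{(H(x)-v)/\eps}$. We integrate this bound against $\mu$ on the bounded set $\{H\le v\}$, and add $\mu(H>v)\le\ee^{-v/\eps}\int\ee^{v-H}\dd x$, which holds for $\eps\le1$.
\end{proof}

\begin{lem}[Change of initial condition]\label{lem:girsanov}
  Let $x,y\in\R^{2d}$ and $t\in(0,1]$. There is an adapted process $v$ with $|v_s|\le C|x-y|t^{-2}\eps^{-1/2}$ such that, for all bounded Borel $f$,
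  \begin{equation*}
    P_tf(y)=\Exp_x[\mathcal{E}f(X_t)],\qquad\mathcal{E}:=\exp\Big(-\int_0^tv_s\cdot\dd W_s-\frac12\int_0^t|v_s|^2\dd s\Big).
  \end{equation*}
  In particular, $P_tf$ is continuous.
\end{lem}
\begin{proof}
  Let $\psi:[0,t]\to\R^d$ be the cubic polynomial with $(\psi,\dot\psi)(0)=y-x$ and $(\psi,\dot\psi)(t)=0$. If $X_0=x$, the process $X+(\psi,\dot\psi)$ starts from $y$, coincides with $X$ at time $t$, and solves~\eqref{eq:Langevin} with $W$ replaced by $W+\int_0^\cdot v_s\dd s$, where
  \begin{equation*}
    \sqrt{2\gamma\eps}\,v_s=\ddot\psi(s)+\gamma\dot\psi(s)+\nabla V(q_s+\psi(s))-\nabla V(q_s).
  \end{equation*}
  We conclude with the Girsanov theorem.
\end{proof}

\begin{lem}[No trap outside the well]\label{lem:trap}
  Let $\delta>0$. For $\eps$ small enough,
  \begin{equation*}
    \Pr_x(\tau\wedge\tau_a>t)\le2\exp(-t\,\ee^{-\delta/\eps}),\qquad x\in\bar D,\quad t\ge0.
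  \end{equation*}
\end{lem}
\begin{proof}
  By the Markov property, it suffices to find $T_0$, independent of $\eps$, such that $\Pr_x(\tau\wedge\tau_a\le T_0)\ge\ee^{-\delta/(2\eps)}$ on $\bar D$. By~\eqref{eq:fast} we may restrict $x$ to a compact subset of $\bar D$, and it is then enough to prove such a bound in a neighbourhood of each point.

  Consider the open set $G:=(\R^{2d}\setminus\bar D)\cup\{x\in D:H(x)<a\}$. We claim that, from each $x\in\bar D$, the equation $\ddot q=-\nabla V(q)-\gamma\dot q+\sqrt{2\gamma}\,u$ can be steered into $G$ in finite time with $\int|u|^2\dd t<\delta$. Start with $u=0$. If the orbit never meets $G$, it stays in $\bar D\cap\{H\ge a\}$. This set contains finitely many equilibria, so by LaSalle's principle the orbit converges to one of them, say $(z,0)$. By~(\ref{ass:A2}) there are points $z'$ arbitrarily close to $z$ with $V(z')<V(z)$. After a long wait, a cubic interpolation of unit duration leads to $(z',0)$ with an arbitrarily small control. If $(z',0)\notin G$, we start again from this point. The successive critical values decrease strictly, so the number of steps is at most the number of these equilibria. This proves the claim.

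  If $X_0$ is close to $x$ and $\sqrt\eps\,W$ is uniformly close to $\int_0^\cdot u\,\dd t$, then $X$ also visits $G$, and $\tau\wedge\tau_a$ is at most the time of this visit. By Schilder's theorem, the condition on $W$ has probability at least $\ee^{-\delta/(2\eps)}$ for small $\eps$.
\end{proof}

\subsection{The flux formula}

In this subsection $\eps>0$ is arbitrary, $V$ is any smooth function with Lipschitz gradient, and $\dom$ is any open set. The measure $\mu$ may thus be infinite. This generality is needed in Section~\ref{s:linear}.

We use two known facts. The first is reversibility up to velocity reversal~\cite[Section~2.2.3]{LelRouSto10}: under $\Pr_\mu$, the process $X$ is stationary and, for each $T>0$,
\begin{equation}\label{eq:reversal}
  (X_t)_{t\le T}\quad\text{and}\quad(\Rev X_{T-t})_{t\le T}\quad\text{have the same distribution.}
\end{equation}
The second is that a process started outside $\Gamma^0$ almost surely never visits $\Gamma^0$; see~\cite[Proposition~2.7]{LelRamRey:kfp} and~\cite[Lemma~3.1]{LelRamRey:hill}. Both facts extend to the present setting by localisation: one considers paths whose position stays in a large ball, modifies $V$ outside this ball, and covers $\Sigma$ by countably many pieces of boundaries of bounded $C^2$ sets.

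\begin{prop}[Flux formula]\label{prop:flux}
  Let $f\ge0$ be a Borel function on $D$, and $G\ge0$ a Borel function on $(0,+\infty)\times\Sigma\times\R^d$. Then
  \begin{multline*}
    \int_Df(y)\,\Exp_y[G(\tau,X_\tau);\tau<+\infty,\,q_\tau\in\Sigma]\,\mu(\dd y)\\
    =\int_0^{+\infty}\int_{\Gamma^+}G(t,x)\,P^D_t(f\circ\Rev)(\Rev x)\,J(\dd x)\,\dd t.
  \end{multline*}
\end{prop}
\begin{proof}
  \emph{Step 1.} We prove the Rice formula
  \begin{equation}\label{eq:rice}
    \Exp_\mu\Big[\sum_{s>0:\,X_s\in\Gamma^-}F(s,X_s)\Big]=\int_0^{+\infty}\int_{\Gamma^+}F(s,\Rev x)\,J(\dd x)\,\dd s
  \end{equation}
  for Borel $F\ge0$. Both sides define measures on $(0,+\infty)\times\Gamma^-$. It therefore suffices to consider a chart $(U,g)$ and a continuous function $F\ge0$ on $\R\times\R^{2d}$ supported in $(0,T)\times K$, where $K$ is a compact subset of $\{q\in U,\ p\cdot\nabla g(q)<0\}$. Let $K'$ be a compact neighbourhood of $K$ in the same open set.

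  A \emph{visit} begins when $X$ hits $K$ and ends when it next leaves the interior of $K'$. Let $\mathcal{N}$ be the number of visits which begin before $T$. There is $t_0>0$ such that, conditionally on the past, each visit lasts at least $t_0$ with probability at least $1/2$. Hence
  \begin{equation*}
    \frac{t_0}{2}\,\Exp_\mu[\mathcal{N}]\le\Exp_\mu\Big[\int_0^{T+t_0}\one_{K'}(X_s)\,\dd s\Big]=(T+t_0)\mu(K')<+\infty.
  \end{equation*}
  During a visit, $s\mapsto g(q_s)$ has a negative derivative. The function $n_F(b):=\sum_{s:\,g(q_s)=b}F(s,X_s)$ is therefore continuous in $b$ and bounded by $\|F\|_\infty\mathcal{N}$, and a change of variable gives
  \begin{equation*}
    \frac1{2\eta}\int_{-\eta}^\eta n_F(b)\,\dd b=\frac1{2\eta}\int_0^TF(s,X_s)\,|p_s\cdot\nabla g(q_s)|\,\one_{\{|g(q_s)|<\eta\}}\,\dd s.
  \end{equation*}
  We integrate with respect to $\Pr_\mu$ and let $\eta\to0$. Dominated convergence on the left, and stationarity and the coarea formula on the right, yield~\eqref{eq:rice}.

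  \emph{Step 2.} On $\{q_\tau\in\Sigma\}$ we have $X_\tau\in\Gamma^+\cup\Gamma^0$, hence $X_\tau\in\Gamma^+$ almost surely. So we may assume that $G$ vanishes outside $(0,T)\times\Rev K$, where $K$ is a compact subset of $\Gamma^-$ lying over one chart. The left-hand side of the claimed identity is
  \begin{equation*}
    \Exp_\mu\Big[\sum_{0<t<T:\,X_t\in\Rev K}G(t,X_t)\,f(X_0)\,\one_{\{q_u\in\dom\text{ for all }u\in[0,t)\}}\Big].
  \end{equation*}
  By~\eqref{eq:reversal}, it is equal to
  \begin{equation*}
    \Exp_\mu\Big[\sum_{0<s<T:\,X_s\in K}G(T-s,\Rev X_s)\,f(\Rev X_T)\,\one_{\{q_u\in\dom\text{ for all }u\in(s,T]\}}\Big].
  \end{equation*}
  The times at which $X_s\in K$ form a locally finite sequence of stopping times, as there is at most one per visit. By the strong Markov property, the last two factors can be replaced with $P^D_{T-s}(f\circ\Rev)(X_s)$. It remains to apply~\eqref{eq:rice}.
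\end{proof}

\section{Proof of Theorem~\ref{theo:flux}}\label{s:flux}

Proposition~\ref{prop:flux} with $f=\varphi\circ\Rev$ shows that $k$ does not charge $\Gamma^-\cup\Gamma^0$, and that
\begin{equation}\label{eq:exact}
  k(S)=\frac{\int_S\varphi(\Rev x)\,J(\dd x)}{\int_D\varphi\,\dd\mu},\qquad S\subset\Gamma^+.
\end{equation}
We have to compare $\varphi$ with $h$, and the exit law from a point with the exit law from $\nu$. Both comparisons follow from the Harnack inequality of Subsection~\ref{ss:level}, whose constant is exponentially close to $1$. We recall that $\theta=\ee^{-1/\eps^2}$.

\subsection{Levelling in the well}\label{ss:level}

For $\varrho\in\R$, let us call a Borel function $u:D\to[0,1]$ \emph{$\varrho$-harmonic} if
\begin{equation*}
  |\ee^{-\varrho t}P^D_tu(x)-u(x)|\le\Pr_x(\tau\le t),\qquad x\in D,\quad t\in(0,1].
\end{equation*}
The function $\varphi$ is $(-\lambda)$-harmonic. For $\varrho\ge0$, the Markov property shows that $x\mapsto\Exp_x[\ee^{-\varrho\tau};X_\tau\in S]$ is $\varrho$-harmonic. Extending $u$ by $0$ outside $D$, we have
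\begin{equation}\label{eq:almost}
  |P_tu(x)-\ee^{\varrho t}u(x)|\le(1+\ee^{\varrho t})\,\Pr_x(\tau\le t),\qquad x\in D,\quad t\in(0,1].
\end{equation}
For fixed $\eps$, the right-hand side is $o(t)$ locally uniformly in $D$, by~\eqref{eq:short}. By Lemma~\ref{lem:girsanov}, $u$ is thus continuous on $D$. For $\psi\in C^\infty_c(D)$, \eqref{eq:reversal} gives
\begin{equation*}
  \int\psi\,(P_tu-u)\,\dd\mu=\int(u\circ\Rev)\,\big(P_t(\psi\circ\Rev)-\psi\circ\Rev\big)\,\dd\mu.
\end{equation*}
Dividing by $t$ and letting $t\to0$, we get $\mathcal{L}u=\varrho u$ in the sense of distributions on $D$. By H\"ormander's theorem, $u$ is smooth on $D$.

\begin{prop}[Levelling]\label{prop:level}
  There exists $c_0>0$ such that, for $\eps$ small enough, $\lambda\le\ee^{-c_0/\eps}$ and every $\varrho$-harmonic function $u$ with $|\varrho|\le\lambda$ satisfies
  \begin{equation*}
    u(x)+\theta\le(1+\ee^{-c_0/\eps})(u(y)+\theta),\qquad x,y\in K_a.
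  \end{equation*}
\end{prop}
\begin{proof}
  By~(\ref{ass:A1}), the open set $\mathscr{U}:=\{x\in D:H(x)<V_*\}$ is connected. We may thus choose a connected finite union of open balls $\mathscr{U}_0$ and an open set $\mathscr{U}_1$ such that $K_a\subset\mathscr{U}_0$, $\bar{\mathscr{U}}_0\subset\mathscr{U}_1$ and $\bar{\mathscr{U}}_1\subset\mathscr{U}$. Let $b:=\max_{\bar{\mathscr{U}}_1}H$ and fix $b<b'<b''<V_*$. Let $\iota_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,b']$ and to $0$ on $[b'',+\infty)$. Then $\iota:=\iota_0(H)\one_D$ belongs to $C_c^\infty(D)$, and $\mathcal{T}\iota=0$.

  \medskip\noindent\emph{Step 1: derivatives in $p$.} The function $w:=\log(u+\theta)$ satisfies
  \begin{equation}\label{eq:log}
    \mathcal{L}w=\frac{\varrho u}{u+\theta}-\gamma\eps|\nabla_pw|^2.
  \end{equation}
  The operator $\mathcal{T}$ is antisymmetric in $L^2(\mu)$ and $\mathcal{T}\iota^2=0$. Therefore
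  \begin{equation*}
    -\int\iota^2\mathcal{L}w\,\dd\mu=2\gamma\eps\int\iota\,\nabla_p\iota\cdot\nabla_pw\,\dd\mu\le\frac{\gamma\eps}{2}\int\iota^2|\nabla_pw|^2\dd\mu+2\gamma\eps\int|\nabla_p\iota|^2\dd\mu.
  \end{equation*}
  Since $H\ge b'$ on the support of $\nabla_p\iota$, we obtain
  \begin{equation}\label{eq:caccioppoli}
    \frac{\gamma\eps}{2}\int\iota^2|\nabla_pw|^2\dd\mu-\varrho\int\iota^2\frac{u}{u+\theta}\,\dd\mu\le C\ee^{-b'/\eps}.
  \end{equation}
  As $\varphi>0$ on $D$, the same computation applies to $u=\varphi$ and $\varrho=-\lambda$, with $0$ in place of $\theta$. It gives $\lambda\int\iota^2\dd\mu\le C\ee^{-b'/\eps}$. Returning to~\eqref{eq:caccioppoli} with $|\varrho|\le\lambda$, we deduce that $\eps\int\iota^2|\nabla_pw|^2\dd\mu\le C\ee^{-b'/\eps}$. On $\mathscr{U}_1$, we have $\iota=1$ and the density of $\mu$ is at least $\ee^{-b/\eps}$. Hence, for small $\eps$,
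  \begin{equation}\label{eq:small}
    \lambda\le\eta,\qquad\|\nabla_pw\|_{L^2(\mathscr{U}_1,\dd x)}\le\eta,\qquad\text{where }\eta:=\ee^{-(b'-b)/(3\eps)}.
  \end{equation}

  \medskip\noindent\emph{Step 2: derivatives in $q$.} By~\eqref{eq:log},
  \begin{equation*}
    \mathcal{T}w=\frac{\varrho u}{u+\theta}-\gamma\eps|\nabla_pw|^2-\gamma\eps\Delta_pw+\gamma p\cdot\nabla_pw.
  \end{equation*}
  Together with~\eqref{eq:small}, this gives $|\int\psi\,\mathcal{T}w\,\dd x|\le C\eta\|\psi\|_{C^1}$ for $\psi\in C_c^\infty(\mathscr{U}_1)$. Since $\partial_{q_i}=\partial_{p_i}\mathcal{T}-\mathcal{T}\partial_{p_i}$,
  \begin{equation*}
    \int\psi\,\partial_{q_i}w\,\dd x=-\int\partial_{p_i}\psi\,\mathcal{T}w\,\dd x+\int\mathcal{T}\psi\,\partial_{p_i}w\,\dd x.
  \end{equation*}
  The full gradient thus satisfies $|\int\psi\,\nabla w\,\dd x|\le C\eta\|\psi\|_{C^2}$. Let $w_\delta$ be the convolution of $w$ with a standard mollifier of radius $\delta:=\eta^{1/(4d+4)}$. On $\mathscr{U}_0$ we have $|\nabla w_\delta|\le C\eta\,\delta^{-2d-2}=C\eta^{1/2}$. Any two points of $\mathscr{U}_0$ are joined in $\mathscr{U}_0$ by a path of bounded length, so that
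  \begin{equation}\label{eq:osc}
    |w_\delta(x)-w_\delta(y)|\le C\eta^{1/2},\qquad x,y\in K_a.
  \end{equation}

  \medskip\noindent\emph{Step 3: removal of the mollifier.} Let $x,y\in\bar{\mathscr{U}}_1$ with $|x-y|\le\delta$. We apply Lemma~\ref{lem:girsanov} with $t=\eps^2$. Since $\delta$ is exponentially small, $\int_0^t|v_s|^2\dd s\le C\delta^2\eps^{-7}\le\delta$. Hence $\Exp[\mathcal{E}^2]\le\ee^\delta$, and the exponential martingale inequality gives $\Pr(\log\mathcal{E}>\delta^{1/4})\le\exp(-\delta^{-1/2}/2)$. As $0\le u\le1$, the Cauchy--Schwarz inequality yields
  \begin{equation*}
    P_tu(y)\le\ee^{\delta^{1/4}}P_tu(x)+2\exp(-\delta^{-1/2}/4).
  \end{equation*}
  By~\eqref{eq:almost} and~\eqref{eq:short}, $P_tu=\ee^{\varrho t}u+O(\ee^{-c/\eps^3})$ on $\bar{\mathscr{U}}_1$. All the additive errors are $o(\theta^2)$, so $u(y)\le\ee^{\delta^{1/4}}u(x)+\theta^2$. Since $\theta\le\delta^{1/4}$, this gives $u(y)+\theta\le\ee^{\delta^{1/4}}(u(x)+\theta)$. By symmetry $|w(x)-w(y)|\le\delta^{1/4}$, and therefore $|w-w_\delta|\le\delta^{1/4}$ on $K_a$. With~\eqref{eq:osc}, the oscillation of $w$ on $K_a$ is exponentially small, uniformly in $u$.
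\end{proof}

\subsection{Completion of the proof}

Set $\bar\tau:=\tau\wedge\tau_a$ and $T:=\ee^{c_0/(2\eps)}$, so that $\lambda T\le\ee^{-c_0/(2\eps)}$. By Lemma~\ref{lem:trap}, $\Pr_x(\bar\tau>t)\le2\ee^{-bt}$ with $b:=\ee^{-c_0/(4\eps)}\ge2\lambda$. Consequently,
\begin{equation}\label{eq:tail}
  \sup_{x\in\bar D}\Exp_x\big[\ee^{\lambda\bar\tau};\bar\tau>T\big]\le4\ee^{-bT/2}\le\theta.
\end{equation}

\begin{proof}[Proof of~\eqref{it:flux:1} and~\eqref{it:flux:2}]
  For $x\in\bar D$ and $t>0$, the identity $\varphi=\ee^{\lambda t}P_t^D\varphi$ and the strong Markov property give
  \begin{equation*}
    \varphi(x)=\Exp_x\big[\ee^{\lambda\tau_a}\varphi(X_{\tau_a});\tau_a<\tau,\,\tau_a\le t\big]+\ee^{\lambda t}\,\Exp_x[\varphi(X_t);\bar\tau>t].
  \end{equation*}
  The last term vanishes as $t\to+\infty$, hence
  \begin{equation}\label{eq:phi}
    \varphi(x)=\Exp_x\big[\ee^{\lambda\tau_a}\varphi(X_{\tau_a});\tau_a<\tau\big].
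  \end{equation}
  Taking the supremum in $x$ and using~\eqref{eq:tail}, we find $1\le\ee^{\lambda T}\max_{K_a}\varphi+\theta$. By Proposition~\ref{prop:level}, it follows that $\varphi=1+O(\ee^{-c/\eps})$ on $K_a$. Inserting this in~\eqref{eq:phi} and using~\eqref{eq:tail} again, we get
  \begin{equation*}
    \varphi=(1+O(\ee^{-c/\eps}))\,h+O(\theta)\qquad\text{uniformly on }\bar D.
  \end{equation*}
  Since $a>\min_{\bar\dom}V$, we have $\mu(D\setminus K_a)\le\ee^{-c/\eps}Z$. Therefore
  \begin{equation}\label{eq:mass}
    \int_D\varphi\,\dd\mu=(1+O(\ee^{-c/\eps}))Z,\qquad\nu(K_a)=1+O(\ee^{-c/\eps}).
  \end{equation}
  In view of~\eqref{eq:exact}, this proves~\eqref{it:flux:1}. Moreover $\nu\le2\mu/Z$, so that
  \begin{equation*}
    \frac{1-\ee^{-\lambda}}{\lambda}\,k(\{H\ge v\})=\Pr_\nu(\tau\le1,\,H(X_\tau)\ge v)\le\frac2Z\,\Pr_\mu\Big(\sup_{t\le1}H(X_t)\ge v\Big).
  \end{equation*}
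  Lemma~\ref{lem:energy} now gives~\eqref{it:flux:2}.
\end{proof}

\begin{proof}[Proof of~\eqref{it:flux:3}]
  The function $u(x):=\Exp_x[\ee^{-s\lambda\tau};X_\tau\in S]$ is $s\lambda$-harmonic, and $\nu(u)=\Pr_\nu(X_\tau\in S)/(1+s)$. By the strong Markov property,
  \begin{equation*}
    \nu(u)=\Exp_\nu\big[\ee^{-s\lambda\tau};X_\tau\in S,\,\tau<\tau_a\big]+\Exp_\nu\big[\ee^{-s\lambda\tau_a}u(X_{\tau_a});\tau_a<\tau\big].
  \end{equation*}
  By~\eqref{eq:tail} and the independence of $\tau$ and $X_\tau$, the first term is at most
  \begin{equation*}
    \Pr_\nu(\tau\le T,\,X_\tau\in S)+\theta\le2\lambda T\,\nu(u)+\theta.
  \end{equation*}
  We have $\nu(K_a)\le\Exp_\nu[\ee^{-s\lambda\tau_a};\tau_a<\tau]\le1$. By~\eqref{eq:mass} and Proposition~\ref{prop:level}, the second term is thus $(1+O(\ee^{-c/\eps}))u(x)+O(\theta)$, for any $x\in K_a$. This proves the first estimate.

  Now take $S=\partial\dom\times\R^d$. With $s=1$, we get $\Pr_x(\lambda\tau\le2)\ge\Exp_x[\ee^{-\lambda\tau}]-\ee^{-2}\ge1/4$ on $K_a$. By~\eqref{eq:tail}, $\Pr_x(\lambda\tau\le3)\ge1/8$ on the whole of $D$, and the Markov property gives $\sup_{x\in D}\Exp_x[(\lambda\tau)^2]\le C$. Hence, for $x\in K_a$ and $s\in(0,1]$,
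  \begin{equation*}
    \lambda\,\Exp_x[\tau]=\frac{1-\Exp_x[\ee^{-s\lambda\tau}]}{s}+O(s)=1+O(s)+O(\ee^{-c/\eps}/s).
  \end{equation*}
  We choose $s=\ee^{-c/(2\eps)}$.
\end{proof}

\section{Proofs of Theorem~\ref{theo:rates} and Corollary~\ref{cor:total}}\label{s:rates}

Let $z$ be a gate. Theorem~\ref{theo:flux} gives
\begin{equation}\label{eq:ratio}
  \frac{k_z}{k_z^\tst}=(1+O(\ee^{-c/\eps}))\int h(\Rev x)\,\pi_z(\dd x)+O(\theta).
\end{equation}
Under $\pi_z$, the complement of any fixed neighbourhood of $x_z$ has exponentially small mass, and $p\cdot\nor(q)$ has the density $\eps^{-1}v\,\ee^{-v^2/(2\eps)}$ on $(0,+\infty)$. It remains to study $h$ near $x_z$. We take the three cases of Theorem~\ref{theo:rates} in order of increasing difficulty, and we write
\begin{equation*}
  \Xi_j:=\sup_{t\le1}|W_{j+t}-W_j|,\qquad j=0,1,\ldots
\end{equation*}

\subsection{Open slope gates}

At a slope gate, $\nabla V(z)$ is normal to $\Sigma$, and the position along the descending orbit is $z-t^2\nabla V(z)/2+o(t^2)$. If the gate is open, we must therefore have $\partial_\nor V(z)>0$.

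\begin{lem}[No recrossing on a slope]\label{lem:slope}
  Let $z\in\Sigma$ with $\partial_\nor V(z)>0$. Assume that $(\Phi_t(x_z))_{t>0}$ is contained in $D$ and meets $\{H<V_*\}$. Then, for all $x=(q,p)\in\Gamma^+$ in a fixed neighbourhood of $x_z$,
  \begin{equation*}
    1-h(\Rev x)\le\ee^{-c\,p\cdot\nor(q)/\eps}+\ee^{-c/\eps}.
  \end{equation*}
\end{lem}
\begin{proof}
  Let $(U,g)$ be a chart at $z$, and let $v_t:=p_t\cdot\nabla g(q_t)$ be the derivative of $g(q_t)$. The martingale part of $v$ is $\sqrt{2\gamma\eps}\int\nabla g(q_t)\cdot\dd W_t$, and its drift is $p\cdot\nabla^2g\,p-\nabla g\cdot\nabla V-\gamma p\cdot\nabla g$. On a small open ball $B$ centred at $x_z$, this drift is bounded above by a negative constant. For $c$ small enough, $\ee^{cv_t/\eps}$ is thus a supermartingale until $X$ leaves $B$. Starting from $\Rev x\in B$, the probability that $v$ vanishes before $X$ leaves $B$ is at most $\ee^{cv_0/\eps}$, where $v_0=-|\nabla g(q)|\,p\cdot\nor(q)$.

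  Choose $0<t_0<t_1$ such that $\Phi_t(x_z)\in B$ for $t\in[0,t_0]$ and $H(\Phi_{t_1}(x_z))<a$. If $x$ is close enough to $x_z$, then by~\eqref{eq:gronwall}, with probability at least $1-\ee^{-c/\eps}$, the process stays in $B$ on $[0,t_0]$, stays in $D$ on $[t_0,t_1]$, and is in $K_a$ at time $t_1$. If in addition $v<0$ on $[0,t_0]$, then $g(q_t)<0$ on $(0,t_0]$, and $\tau_a<\tau$.
\end{proof}

Since $\int_0^{+\infty}\ee^{-cv/\eps}\eps^{-1}v\,\dd v=\eps/c^2$, we get $\int(1-h\circ\Rev)\,\dd\pi_z=O(\eps)$. With~\eqref{eq:ratio}, this proves Theorem~\ref{theo:rates}~\eqref{it:rates:2}.

\subsection{Shadowed gates}

Theorem~\ref{theo:rates}~\eqref{it:rates:3} follows from~\eqref{eq:ratio} and the next lemma.

\begin{lem}[Survival near a shadowed gate]\label{lem:shadow}
  If $z$ is shadowed, then $h\le\ee^{-c/\eps}$ on a fixed neighbourhood of $x_z$ in $\bar D$.
\end{lem}
\begin{proof}
  We claim that there exists $\eta>0$ such that no solution to~\eqref{eq:Langevin} started in $\bar D$, whatever the continuous driving path $\sqrt\eps\,W$, satisfies simultaneously
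  \begin{equation*}
    |X_0-x_z|\le\eta,\qquad\tau_a<\tau,\qquad\sqrt\eps\,\Xi_j\le\eta\quad\text{for all }j\le\tau_a.
  \end{equation*}
  Otherwise there are such solutions $X^n$ with $\eta_n\to0$. Let us keep their driving paths constant after time $\tau_a$. As $K_a$ is positively invariant, each $X^n$ then stays in $\bar D$ forever. By~\eqref{eq:gronwall}, $X^n_{s+t}-\Phi_t(X^n_s)\to0$, uniformly in $s\ge0$ and locally uniformly in $t\ge0$.

  For a slope gate, $X^n$ converges to the descending orbit, which is thus contained in $\bar D$. This is a contradiction. For a saddle gate, let $B$ be a closed ball centred at $x_z$ and disjoint from $K_a$. By the unstable manifold theorem, we may take $B$ so small that an orbit which stays in $B$ for all negative times lies on the unstable manifold. The first time $t_n$ at which $X^n$ hits $\partial B$ is finite, and $t_n\to+\infty$ because $x_z$ is an equilibrium. Along a subsequence, $X^n_{t_n+\cdot}$ converges locally uniformly on $\R$ to an orbit which is contained in $\bar D$, lies in $B$ for $t\le0$, and is on $\partial B$ at $t=0$. This orbit is $\zeta^+$ or $\zeta^-$. Neither is contained in $\bar D$, and the claim is proved.

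  For $|x-x_z|\le\eta$ and any $T>0$, the claim gives
  \begin{equation*}
    h(x)\le\Pr_x(\tau\wedge\tau_a>T)+(T+1)\,\Pr(\sqrt\eps\,\Xi_0>\eta).
  \end{equation*}
  The last probability is at most $C\ee^{-\eta^2/(2d\eps)}$. We conclude by Lemma~\ref{lem:trap}, with $\delta=\eta^2/(8d)$ and $T=\ee^{2\delta/\eps}$.
\end{proof}

\subsection{Open saddle gates}\label{ss:saddle}

On the scale $\sqrt\eps$ around $x_z$, the dynamics is approximated by the \emph{linear model} $\hat X=(Q,P)$, defined by
\begin{equation}\label{eq:linear}
  \dd Q_t=P_t\,\dd t,\qquad\dd P_t=-\nabla^2V(z)\,Q_t\,\dd t-\gamma P_t\,\dd t+\sqrt{2\gamma}\,\dd W_t.
\end{equation}
This is~\eqref{eq:Langevin} with temperature $1$ and potential $Q\cdot\nabla^2V(z)Q/2$. We take the half-space $\{\nor(z)\cdot Q<0\}$ as its state, and denote the corresponding objects by $\hat D$, $\hat\tau$, $\hat\mu$, $\hat\Gamma^+$ and $\hat J$. The measure $\hat J$ is finite, because $\nabla^2V(z)$ is positive definite on $\nor(z)^\perp$. We set $\hat h(y):=\Pr_y(\hat\tau=+\infty)$.

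Let $A$ be the drift matrix of~\eqref{eq:linear}. We decompose vectors of $\R^{2d}$ as $\uu\,(e_1,\alpha e_1)+\st$, where $\uu\in\R$ and $\st$ belongs to the stable subspace of $A$. On this subspace we choose a norm such that $\|\ee^{tA}\st\|\le\ee^{-bt}\|\st\|$ for $t\ge0$, with $b>0$. The components of $\hat X_t$ are written $(\hat\uu_t,\hat\st_t)$, and those of $X_t-x_z$ are written $(\uu_t,\st_t)$. The process $\hat\uu$ solves a scalar linear equation with drift $\alpha\hat\uu$ and nonzero noise, see~\eqref{eq:u} below. Hence
\begin{equation*}
  \xi_+:=\lim_{t\to+\infty}\ee^{-\alpha t}\,\hat\uu_t
\end{equation*}
exists almost surely and is a nondegenerate Gaussian variable. Finally, we introduce the truncated cones
\begin{equation*}
  \mathcal{C}^\pm:=\{x_z+\uu\,(e_1,\alpha e_1)+\st:\ 0<\pm\uu\le r_0,\ \|\st\|\le2\eta|\uu|\}.
\end{equation*}
On these sets, $g(q)=|\nabla g(z)|\,\uu\,(n_1+O(\eta+r_0))$. We fix $\eta$ and $r_0$ so small that $\mathcal{C}^-\subset D$, that $\mathcal{C}^+\cap\bar D=\varnothing$, and that $|q-z|<r/2$ on $\mathcal{C}^\pm$.

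\begin{lem}[Leaving the saddle point]\label{lem:leave}
  Let $X^\eps$ start from $x_\eps$, where $(x_\eps-x_z)/\sqrt\eps\to y$. Let $\hat X$ start from $y$ and be driven by the same Brownian motion. Almost surely, the following holds, with $\pm$ the sign of $\xi_+$.
  \begin{enumerate}[label=(\roman*),ref=\roman*]
    \item\label{it:leave:1} $(X^\eps-x_z)/\sqrt\eps$ converges to $\hat X$, locally uniformly in time.
    \item\label{it:leave:2} There are integers $j_0$ and $j_\eps\to+\infty$ such that, for small $\eps$, $X^\eps_t\in\mathcal{C}^\pm$ for all $t\in[j_0,j_\eps]$. Every sequence $\eps\to0$ has a subsequence along which $X^\eps_{j_\eps+\cdot}$ converges locally uniformly to a time translate of $\zeta^\pm$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The rescaled drifts have a common Lipschitz constant and converge locally uniformly to the linear drift. The Gronwall lemma gives~\eqref{it:leave:1}.

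  Almost surely, $\xi_+\ne0$ and $\Xi_j\le L(1+j)$ for all $j$, with some finite $L$. We fix such a realisation and assume that $\xi_+>0$, the other case being symmetric. Then $\hat\uu_t\sim\xi_+\ee^{\alpha t}$, while $\|\hat\st_t\|=O(1+t)$. By~\eqref{eq:gronwall} and Taylor's formula, for $t\in[0,1]$ and $|X_j^\eps-x_z|\le1$,
  \begin{equation}\label{eq:step}
    |X^\eps_{j+t}-x_z-\ee^{tA}(X^\eps_j-x_z)|\le C\big(|X^\eps_j-x_z|^2+\sqrt\eps\,L(1+j)\big).
  \end{equation}
  Consider the property
  \begin{equation*}
    (\mathrm{P}_j):\qquad\|\st_j\|<\eta\,\uu_j\quad\text{and}\quad\uu_j>\sqrt\eps\,\ee^{\alpha j/2}.
  \end{equation*}
  Fix $\delta\in(0,1)$ so small that
  \begin{equation*}
    \ee^\alpha-\delta\ge\ee^{\alpha/2},\qquad\eta\,\ee^{-b}+\delta\le\eta,\qquad\eta+\delta\le2\eta(1-\delta).
  \end{equation*}
  Under $(\mathrm{P}_j)$, the right-hand side of~\eqref{eq:step} is at most $C(\uu_j+L(1+j)\ee^{-\alpha j/2})\,\uu_j$. We may thus choose $r_1\le r_0/(2\ee^\alpha)$ small and $j_0$ large, so that whenever $j\ge j_0$, $\uu_j\le r_1$ and $(\mathrm{P}_j)$ holds,
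  \begin{equation*}
    |\uu_{j+t}-\ee^{\alpha t}\uu_j|\le\delta\uu_j,\qquad\|\st_{j+t}\|\le(\eta\,\ee^{-bt}+\delta)\,\uu_j,\qquad t\in[0,1].
  \end{equation*}
  These bounds imply that $X^\eps_{j+t}\in\mathcal{C}^+$ for $t\in[0,1]$, that $(\mathrm{P}_{j+1})$ holds, and that
  \begin{equation}\label{eq:growth}
    \ee^{\alpha/2}\uu_j\le\uu_{j+1}\le2\ee^\alpha\uu_j.
  \end{equation}
  We enlarge $j_0$ so that $\|\hat\st_{j_0}\|<\eta\,\hat\uu_{j_0}$ and $\hat\uu_{j_0}>\ee^{\alpha j_0/2}$. By~\eqref{it:leave:1}, $(\mathrm{P}_{j_0})$ holds for small $\eps$, and $\uu_{j_0}$ is of order $\sqrt\eps$.

  Let $j_\eps$ be the first $j\ge j_0$ with $\uu_j>r_1$. By induction, $X^\eps$ stays in $\mathcal{C}^+$ on $[j_0,j_\eps]$, and~\eqref{eq:growth} shows that $j_\eps\to+\infty$ and $j_\eps=O(\log(1/\eps))$. In particular $\sqrt\eps\max_{j\le2j_\eps}\Xi_j\to0$. Along a subsequence for which $X^\eps_{j_\eps}$ converges, \eqref{eq:gronwall} then shows that $X^\eps_{j_\eps+\cdot}$ converges locally uniformly on $\R$ to an orbit of $\Phi$. This orbit has $\uu\ge r_1$ at time $0$, lies in the closure of $\mathcal{C}^+$ for $t\le0$, and tends to $x_z$ as $t\to-\infty$ by~\eqref{eq:growth}. It is therefore a time translate of $\zeta^+$.
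\end{proof}

\begin{lem}[Limit of the survival probability]\label{lem:limit}
  Let $z$ be an open saddle gate, and let $x_\eps\in\Gamma^+$ with $(x_\eps-x_z)/\sqrt\eps\to y\in\hat\Gamma^+$. Then $h(\Rev x_\eps)\to\hat h(\Rev y)$. Moreover, the probability that an exit at $x_\eps$ is successful converges to $\Pr_y(\xi_+>0)$.
\end{lem}
\begin{proof}
  We apply Lemma~\ref{lem:leave} with the initial conditions $\Rev x_\eps$ and $\Rev y$.

  On $\{\hat\tau<+\infty\}$, the linear model almost surely exits with a positive normal velocity. For small $\eps$, the process $X^\eps$ then leaves $\bar D$ while it is still at distance $O(\sqrt\eps)$ from $x_z$, so that $\tau<\tau_a$.

  On $\{\hat\tau=+\infty\}$ we have $\xi_+<0$, since otherwise $\nor(z)\cdot Q_t\to+\infty$. The functions $g(q^\eps_t)/\sqrt\eps$ vanish at $t=0$ and converge in $C^1([0,j_0])$ to $\nabla g(z)\cdot Q_t$. The limit is negative on $(0,j_0]$ and has a negative derivative at $0$. For small $\eps$, the process $X^\eps$ is therefore in $D$ on $(0,j_0]$. It is then in $\mathcal{C}^-\subset D$ until time $j_\eps$. Afterwards, along subsequences, it converges to $\zeta^-$, which is contained in the open set $D$ and enters $\{H<a\}$. Hence $\tau_a<\tau$ for all small $\eps$.

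  Thus $\one_{\{\tau_a<\tau\}}\to\one_{\{\hat\tau=+\infty\}}$ almost surely, which proves the first assertion. For the second one, we apply Lemma~\ref{lem:leave} with the initial conditions $x_\eps$ and $y$. The position stays in $\mathrm{B}(z,r)$ until time $j_\eps$, and then follows $\zeta^\pm$. By the choice of $r$, for small $\eps$ it leaves $\mathrm{B}(z,r)$ outside $\bar\dom$ if $\xi_+>0$, and inside $\dom$ if $\xi_+<0$.
\end{proof}

We now write $\Sigma_z$ as a graph over $\nor(z)^\perp$, and rescale the tangential position and the velocity by $\sqrt\eps$. In these variables, the density of $\eps^{-d}\ee^{V(z)/\eps}J$ converges pointwise to that of $\hat J$, and it is dominated by a fixed Gaussian function. Theorem~\ref{theo:flux}~\eqref{it:flux:1}, Lemma~\ref{lem:limit} and dominated convergence give
\begin{equation*}
  k_z=\frac{\eps^d\,\ee^{-V(z)/\eps}}{Z}\,(I+o(1)),\qquad I:=\int\hat h(\Rev y)\,\hat J(\dd y).
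\end{equation*}
By the strong Markov property, the quantity $\lambda\,\Pr_\nu(q_\tau\in\Sigma_z,\text{ the exit is successful})$ satisfies the same estimate with $I$ replaced by
\begin{equation*}
  I':=\int\hat h(\Rev y)\,\Pr_y(\xi_+>0)\,\hat J(\dd y).
\end{equation*}
Both integrals are finite. Theorem~\ref{theo:rates}~\eqref{it:rates:1} is therefore a consequence of the next statement, which is proved in Section~\ref{s:linear}.

\begin{prop}[Rates of the linear model]\label{prop:linear}
  We have
  \begin{equation*}
    I'=\frac{\alpha\,(2\pi)^{d-1}}{\sqrt{|\det\nabla^2V(z)|}},\qquad I=\chi_z\,I'.
  \end{equation*}
\end{prop}

\subsection{Proof of Corollary~\ref{cor:total}}

In both cases of the corollary, the orbit which descends from $z\in\mathcal{Z}$ starts in $D$ with energy smaller than $V_*$. It can therefore never reach $\partial D$.

In case~\eqref{it:cor:1}, the points of $\mathcal{Z}$ are thus open gates. They are finitely many, and we take the sets $\Sigma_z$ disjoint. On the rest of $\partial\dom$ we have $V\ge V_*+c$, so this part is negligible by Theorem~\ref{theo:flux}~\eqref{it:flux:2}. We conclude with Theorem~\ref{theo:rates} and Theorem~\ref{theo:flux}~\eqref{it:flux:3}.

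In case~\eqref{it:cor:2}, we cover the compact set $\mathcal{Z}\times\{0\}$ by finitely many of the neighbourhoods given by Lemma~\ref{lem:slope}. The complement of their union has exponentially small mass under $\pi^+$, and $p\cdot\nor(q)$ has the same law under $\pi^+$ as under $\pi_z$. Hence $\int(1-h\circ\Rev)\,\dd\pi^+=O(\eps)$. Theorem~\ref{theo:flux}~\eqref{it:flux:1} gives $k(S)=k^\tst(\Gamma^+)(\pi^+(S)+O(\eps))$ uniformly in $S$, and we conclude again with Theorem~\ref{theo:flux}~\eqref{it:flux:3}.\qed

\section{Proofs of Propositions~\ref{prop:linear} and~\ref{prop:chi}}\label{s:linear}

We have no formula for $\hat h$. Instead of computing it, we interpret $I$ as the number, per unit time, of complete trajectories of the linear model which touch the boundary for the first time. These trajectories can be parametrised explicitly.

\subsection{Complete trajectories of the linear model}

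Define a $\sigma$-finite measure $\mathbb{M}$ on paths $(\hat X_t)_{t\in\R}$ as follows. The point $\hat X_0=y$ is distributed according to $\hat\mu$. Given $y$, the processes $(\hat X_t)_{t\ge0}$ and $(\Rev\hat X_{-t})_{t\ge0}$ are independent solutions to~\eqref{eq:linear}, started from $y$ and $\Rev y$. The variable $\xi_+$ is attached to the first one, and we call $\xi_-$ the analogous variable for the second one.

We write $Q_j(t)$ and $P_j(t)$ for the coordinates in the basis $(e_j)$. The measure $\mathbb{M}$ is a product over $j$. For $j\ge2$, the $j$-th factor is $2\pi/\omega_j$ times the law of the stationary process $Q_j$ which appears in~\eqref{eq:chi}. To describe the first factor, we set
\begin{equation*}
  \alpha':=\alpha+\gamma,\qquad\ell:=\alpha+\alpha',\qquad\Lambda:=\alpha\ell.
\end{equation*}
Then $\alpha\alpha'=\omega^2$, $\alpha/\alpha'=\kappa^2$ and $\Lambda=\alpha^2+\omega^2$.

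\begin{lem}[Decomposition of the unstable mode]\label{lem:decomp}
  Define the process $Y$ by
  \begin{equation*}
    Q_1(t)=\xi_+\ee^{\alpha t}+\xi_-\ee^{-\alpha t}+Y(t),\qquad t\in\R.
  \end{equation*}
  Under the first factor of $\mathbb{M}$, the distribution of $(\xi_+,\xi_-,Y)$ is the product of the measure $\Lambda\omega^{-1}\ee^{\Lambda\xi_+\xi_-}\dd\xi_+\dd\xi_-$ and of the law of $(\Lambda^{-1/2}N_\kappa(\alpha t))_{t\in\R}$.
\end{lem}
\begin{proof}
  \emph{Step 1: dynamics of $Y$.} The unstable component is $\hat\uu=(P_1+\alpha'Q_1)/\ell$, and
  \begin{equation}\label{eq:u}
    \dd\hat\uu_t=\alpha\,\hat\uu_t\,\dd t+\ell^{-1}\sqrt{2\gamma}\,\dd W^1_t.
  \end{equation}
  Given $(Q_1(0),P_1(0))=(Q,P)$, the variables $\xi_\pm$ are therefore independent and Gaussian, with means $(\alpha'Q\pm P)/\ell$ and variance $\gamma/(\alpha\ell^2)$. Moreover, for $t\ge0$,
  \begin{equation*}
    U_t:=\ell\,(\hat\uu_t-\xi_+\ee^{\alpha t})=-\sqrt{2\gamma}\int_t^{+\infty}\ee^{\alpha(t-s)}\dd W^1_s
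  \end{equation*}
  is a centred Gaussian process with covariance $(\gamma/\alpha)\ee^{-\alpha|t-s|}$. It is thus a stationary Ornstein--Uhlenbeck process: $\dd U_t=-\alpha U_t\,\dd t+\sqrt{2\gamma}\,\dd B_t$, for a Brownian motion $B$ which is independent of $U_0$, hence of $\xi_+$. We have $(\partial_t+\alpha')(Q_1-\xi_+\ee^{\alpha t})=U$ and $(\partial_t+\alpha)\ee^{-\alpha t}=0$. It follows that
  \begin{equation}\label{eq:Y}
    \ddot Y+\ell\,\dot Y+\omega^2Y=(\partial_t+\alpha)(\partial_t+\alpha')Y=\sqrt{2\gamma}\,\dot B,\qquad t\ge0.
  \end{equation}
  Likewise, $(Y(-t))_{t\ge0}$ solves~\eqref{eq:Y} with another Brownian motion $\tilde B$. Given $(Q,P,\xi_+,\xi_-)$, the processes $B$ and $\tilde B$ are independent Brownian motions.

  \emph{Step 2: distribution at time $0$.} The vector $(Q,P,\xi_+,\xi_-)$ has the density
  \begin{equation*}
    \frac{\alpha\ell^2}{2\pi\gamma}\exp\Big(\frac{\omega^2Q^2-P^2}{2}-\frac{\alpha}{2\gamma}\big[(\alpha'Q+P-\ell\xi_+)^2+(\alpha'Q-P-\ell\xi_-)^2\big]\Big).
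  \end{equation*}
  Let $Y_0:=Y(0)$ and $Y_1:=\dot Y(0)$, so that $Q=\xi_++\xi_-+Y_0$ and $P=\alpha(\xi_+-\xi_-)+Y_1$. This change of variables has Jacobian $1$, and
  \begin{equation*}
    \alpha'Q\pm P-\ell\xi_\pm=\gamma\xi_\mp+\alpha'Y_0\pm Y_1.
  \end{equation*}
  In the exponent, the coefficient of $\xi_\pm^2$ is $(\omega^2-\alpha^2-\alpha\gamma)/2=0$, that of $\xi_\pm Y_0$ is $\omega^2-\alpha\alpha'=0$, and that of $\xi_\pm Y_1$ is $\mp\alpha\pm\alpha=0$. What remains is
  \begin{equation*}
    \frac{\Lambda}{\omega}\,\ee^{\Lambda\xi_+\xi_-}\times\frac{\ell\omega}{2\pi\gamma}\exp\Big(-\frac{\ell}{2\gamma}\big(\omega^2Y_0^2+Y_1^2\big)\Big).
  \end{equation*}
  Equation~\eqref{eq:Y} is a Langevin dynamics with friction $\ell$ and temperature $\gamma/\ell$, and the second factor is its normalised Gibbs density. By Step~1 and~\eqref{eq:reversal}, given $(\xi_+,\xi_-)$, the process $Y$ is the stationary solution to~\eqref{eq:Y} on $\R$. Its covariance is
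  \begin{equation*}
    \Exp[Y(0)Y(t)]=\frac{\gamma}{\ell\omega^2}\,\frac{\alpha'\ee^{-\alpha|t|}-\alpha\,\ee^{-\alpha'|t|}}{\alpha'-\alpha}=\frac1\Lambda\big(\ee^{-\alpha|t|}-\kappa^2\ee^{-\alpha|t|/\kappa^2}\big),
  \end{equation*}
  in agreement with~\eqref{eq:cov}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:linear}}

Let $\tau_\star:=\inf\{t\in\R:\nor(z)\cdot Q_t\ge0\}\in[-\infty,+\infty]$. The event $\{0<\tau_\star\le1\}$ means that $\hat X_0\in\hat D$, that the backward process never exits, and that the forward process exits before time $1$. We apply Proposition~\ref{prop:flux} to the linear model, with $f=\hat h\circ\Rev$. The function $\hat h$ is invariant under the absorbed semigroup. Taking $G(t,y)=\one_{\{t\le1\}}$, and then $G(t,y)=\one_{\{t\le1\}}\Pr_y(\xi_+>0)$, we obtain
\begin{equation}\label{eq:IM}
  I=\mathbb{M}(0<\tau_\star\le1),\qquad I'=\mathbb{M}(0<\tau_\star\le1,\ \xi_+>0).
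\end{equation}

By Lemma~\ref{lem:decomp},
\begin{equation*}
  \frac{\nor(z)\cdot Q_t}{n_1}=\xi_+\ee^{\alpha t}+\xi_-\ee^{-\alpha t}+\Lambda^{-1/2}N(\alpha t),
\end{equation*}
where $(\xi_+,\xi_-,N)$ is distributed as the product of the measure
\begin{equation*}
  \Lambda\,C_z\,\ee^{\Lambda\xi_+\xi_-}\dd\xi_+\dd\xi_-,\qquad C_z:=\frac{(2\pi)^{d-1}}{\sqrt{|\det\nabla^2V(z)|}},
\end{equation*}
and of the law of the stationary process~\eqref{eq:chi}. Almost surely $N(s)=O(1+|s|)$. In particular $M(N)\ge0$, and $\tau_\star=-\infty$ when $\xi_->0$. On each of the two remaining quadrants, we set
\begin{equation*}
  \xi_-=-\rho\,\ee^{\alpha s},\qquad\xi_+=\pm\rho\,\ee^{-\alpha s},\qquad\dd\xi_+\dd\xi_-=2\alpha\rho\,\dd\rho\,\dd s,\qquad\rho>0,\quad s\in\R.
\end{equation*}
The function $\xi_+\ee^{\alpha t}+\xi_-\ee^{-\alpha t}$ becomes $2\rho\sinh(\alpha(t-s))$ when $\xi_+>0$, and $-2\rho\cosh(\alpha(t-s))$ when $\xi_+<0$. The weight $\ee^{\Lambda\xi_+\xi_-}=\ee^{\mp\Lambda\rho^2}$ does not depend on $s$. By stationarity of $N$, neither does the law of $\tau_\star-s$. For fixed $\rho$ and a fixed sign, the integral over $s\in\R$ of the probability that $0<\tau_\star\le1$ is therefore the probability that $\tau_\star$ is finite.

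When $\xi_+>0$, this probability is $1$, and~\eqref{eq:IM} gives
\begin{equation*}
  I'=\Lambda\,C_z\int_0^{+\infty}2\alpha\rho\,\ee^{-\Lambda\rho^2}\dd\rho=\alpha\,C_z.
\end{equation*}
When $\xi_+<0$, it is $\Pr(M(N)\ge\sqrt\Lambda\,\rho)$, and
\begin{equation*}
  I-I'=\Lambda\,C_z\,\Exp\Big[\int_0^{M(N)/\sqrt\Lambda}2\alpha\rho\,\ee^{\Lambda\rho^2}\dd\rho\Big]=\alpha\,C_z\big(\Exp\big[\ee^{M(N)^2}\big]-1\big).
\end{equation*}
Hence $I=\chi_zI'$.\qed

\subsection{Proof of Proposition~\ref{prop:chi}}

We start with a comparison. Let $N$ and $N'$ be independent, continuous, centred stationary Gaussian processes, with $N'$ nontrivial. The functional $M$ is convex and nonnegative. Given $N$, the variable $M(N+N')$ thus has mean at least $M(N)$, and it is not constant because $N'(0)$ is unbounded. The function $v\mapsto\ee^{v^2}$ is increasing and strictly convex on $[0,+\infty)$, so Jensen's inequality gives
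\begin{equation}\label{eq:compare}
  \Exp\big[\ee^{M(N+N')^2}\big]>\Exp\big[\ee^{M(N)^2}\big]
\end{equation}
whenever the right-hand side is finite.

Now apply Proposition~\ref{prop:linear} to the linear model with $d=1$. Then $\hat J$ is a probability measure and $I'=\kappa$. Since $\hat h<1$, we get $\kappa\chi(\kappa)=I<1$. In particular $\chi(\kappa)$ is finite. The inequality~\eqref{eq:compare} now proves the assertion on $\chi_z$ and, with $N=0$, it gives $\chi(\kappa)>1$. The limit as $\kappa\to1$ follows.

Let $N_0$ be the Ornstein--Uhlenbeck process with covariance $\ee^{-|s|}$. For $\kappa\in[0,1)$, the spectral density of $N_\kappa$ is
\begin{equation*}
  \xi\mapsto\frac1\pi\Big(\frac1{1+\xi^2}-\frac{\kappa^4}{1+\kappa^4\xi^2}\Big),
\end{equation*}
which is strictly decreasing in $\kappa$. For $\kappa'<\kappa$, the process $N_{\kappa'}$ has therefore the law of $N_\kappa+N'$, with $N'$ as above. By~\eqref{eq:compare}, $\chi$ is strictly decreasing on $[0,1)$. A comparison of covariances shows that $N_0(s)/(2\cosh s)$ is a Brownian bridge evaluated at time $\ee^s/(2\cosh s)$. Hence $\Pr(M(N_0)>v)=\ee^{-2v^2}$, and $\chi(0)=2$.

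Finally, $N_0$ has the law of $N_\kappa+\kappa\tilde N_0(\cdot/\kappa^2)$, where $\tilde N_0$ is an independent copy of $N_0$. Almost surely $\tilde N_0(s)=O((1+|s|)^{1/4})$, so that $\sup_s\kappa|\tilde N_0(s/\kappa^2)|/\cosh s\to0$ as $\kappa\to0$. Thus $M(N_\kappa)$ converges in law to $M(N_0)$, and Fatou's lemma gives $\liminf_{\kappa\to0}\chi(\kappa)\ge2$.\qed

\appendix

\section{Proof of Proposition~\ref{prop:qsd}}\label{app:qsd}

As in~\cite{LelRamRey:qsd}, we use the Krein--Rutman theorem. We apply it on the space of bounded Borel functions on $\bar D$, which avoids any question of boundary regularity. The temperature is fixed.

\medskip\noindent\emph{Regularity and irreducibility.} Let $t>0$. For bounded $f$, the function $P^D_tf$ is continuous on $D$: by~\eqref{eq:short}, it is the locally uniform limit as $s\to0$ of $P_s(\one_DP^D_{t-s}f)$, which is continuous by Lemma~\ref{lem:girsanov}. Besides, $P^D_t\one_U>0$ on $D$ for every nonempty open set $U\subset D$. Indeed, since $\dom$ is connected, there is a smooth path $[0,t]\to\dom$ with any prescribed positions and velocities at both ends. It solves~\eqref{eq:Langevin} for some driving path, and the Wiener measure has full support.

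\medskip\noindent\emph{Compactness of $P_2^D$.} Let $|f_n|\le1$. Along a subsequence, $f_n$ converges weakly-$*$ in $L^\infty(\dd x)$ to a Borel function $f$ with $|f|\le1$. By hypoellipticity, the law of $X_1$ has a density, so $P^D_1f_n\to P_1^Df$ pointwise. The functions $g_n:=\sup_{j\ge n}|P^D_1f_j-P^D_1f|$, extended by $0$ outside $\bar D$, decrease to $0$, and
\begin{equation*}
  |P^D_2f_n-P_2^Df|\le\min(P_1g_n,\,2P^D_1\one).
\end{equation*}
The functions $P_1g_n$ are continuous and decrease to $0$. By Dini's theorem they converge locally uniformly. With~\eqref{eq:fast}, we conclude that $P_2^Df_n\to P_2^Df$ uniformly on $\bar D$.

\medskip\noindent\emph{Existence.} For a closed ball $B\subset D$ we have $P^D_2\one_B\ge c\one_B$, so the spectral radius of $P_2^D$ is positive. We write it $\ee^{-2\lambda}$. The Krein--Rutman theorem provides a nonzero bounded function $\varphi_0\ge0$ with $P^D_2\varphi_0=\ee^{-2\lambda}\varphi_0$. This identity shows that $\varphi_0$ is continuous and not identically zero on $D$. The map $t\mapsto\ee^{\lambda t}P_t^D\varphi_0$ is $2$-periodic, so that
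\begin{equation*}
  \varphi:=\int_2^4\ee^{\lambda t}P_t^D\varphi_0\,\dd t
\end{equation*}
satisfies $P_t^D\varphi=\ee^{-\lambda t}\varphi$ for all $t>0$. It is positive on $D$ by irreducibility, and we normalise its supremum to $1$. By~\eqref{eq:reversal}, for bounded $f$,
\begin{equation*}
  \int_D(\varphi\circ\Rev)\,P^D_tf\,\dd\mu=\int_D(f\circ\Rev)\,P_t^D\varphi\,\dd\mu=\ee^{-\lambda t}\int_D(\varphi\circ\Rev)\,f\,\dd\mu.
\end{equation*}
Hence $\nu$ is quasistationary and $\Pr_\nu(\tau>t)=\ee^{-\lambda t}$. Since $\Pr_\nu(\tau\le1)>0$ by~\eqref{eq:fast}, we have $\lambda>0$.

\medskip\noindent\emph{Uniqueness.} A quasistationary distribution $\nu'$ satisfies $\nu'P_t^D=\ee^{-\lambda't}\nu'$ for some $\lambda'$, and integrating $\varphi$ gives $\lambda'=\lambda$. The finite measure $\varphi\nu'$ is then invariant for the Markov semigroup $f\mapsto\ee^{\lambda t}\varphi^{-1}P^D_t(\varphi f)$ on $D$. This semigroup is stochastically continuous, strong Feller and irreducible. By the theorems of Khasminskii and Doob~\cite[Chapter~4]{DaPZab96}, it has at most one invariant probability measure. Therefore $\nu'=\nu$.\qed

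\section{Proof of Proposition~\ref{prop:basin}}\label{app:basin}

The geometric facts in the first point are classical, see for instance~\cite{LelLePNec} and the references therein. We include the short argument.

\medskip\noindent\emph{The assumptions.} Since $\mathscr{A}\subset\dom\subset\bar{\mathscr{A}}$, the set $\dom$ is bounded and connected. Its closure contains no local minimum other than $m$, because the basin of such a minimum would be an open set disjoint from $\mathscr{A}$. This gives~(\ref{ass:A2}). Every gradient line which reaches $m$ from outside a small ball crosses the boundary of that ball, so $V_*>V(m)$. Each connected component of $\well$ contains a local minimum of $V$, hence contains $m$. This gives~(\ref{ass:A1}).

\medskip\noindent\emph{The gates.} The sets $\dom$, $\partial\dom$ and $\mathscr{E}:=\R^d\setminus\bar\dom$ are invariant under the gradient flow. A local minimiser $z$ of $V|_{\partial\dom}$ is therefore a critical point of $V$, of index at least one. By the Morse lemma, $z$ has a small neighbourhood $U$ such that $U^-:=U\cap\{V<V(z)\}$ has two connected components if the index is one, and is connected otherwise. For $U$ small enough, $U^-$ does not meet $\partial\dom$, so each component lies in $\dom$ or in $\mathscr{E}$.

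The flow carries every point which is close to $z$, and not on its local stable manifold, into $U^-$. This manifold has empty interior, and $z$ is in the closure of both open sets $\dom$ and $\mathscr{E}$. Hence $U^-$ meets both of them. The index is thus one, and the two sides of the local stable manifold, which flow into the two components of $U^-$, lie in $\dom$ and in $\mathscr{E}$ respectively. Near $z$, the set $\partial\dom$ therefore coincides with this manifold, which is smooth and orthogonal to $e_1$ at $z$. So $z$ is a saddle gate with $\nor(z)=e_1$.

\medskip\noindent\emph{Large friction.} Fix $r'>0$ such that $\bar{\mathrm{B}}(z,r')\subset U$ contains no other critical point. Let $(q^\gamma,p^\gamma)$ be the descending orbit, parametrised so that $|q^\gamma-z|$ first reaches $r'$ at time $0$. Since $H<V(z)$ along this orbit, $q^\gamma$ stays in a bounded set independent of $\gamma$, and for $t\le0$ it stays in the component of $U^-$ which lies in $\dom$. From
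\begin{equation*}
  p^\gamma(t)=-\int_{-\infty}^t\ee^{-\gamma(t-s)}\nabla V(q^\gamma(s))\,\dd s
\end{equation*}
we get $|p^\gamma|\le C/\gamma$. The paths $t\mapsto q^\gamma(\gamma t)$ are thus uniformly Lipschitz continuous, and
\begin{equation*}
  \frac{\dd}{\dd t}\big(q^\gamma(\gamma t)+\gamma^{-1}p^\gamma(\gamma t)\big)=-\nabla V(q^\gamma(\gamma t)).
\end{equation*}
Any limit point as $\gamma\to+\infty$ is a gradient line. It is at distance $r'$ from $z$ at time $0$, and for $t\le0$ it stays in $\bar{\mathrm{B}}(z,r')\cap\bar\dom$. It is therefore the gradient line which leaves $z$ into $\dom$. By assumption, this line stays in $\dom$ and enters $\well$ in finite time. The convergence is locally uniform and $p^\gamma\to0$ uniformly, so for large $\gamma$ the descending orbit stays in $D$ until its energy is smaller than $V_*$. After that it cannot leave $D$, and the gate is open.\qed

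\begin{thebibliography}{99}

\bibitem{And73} J.~B. Anderson. Statistical theories of chemical reactions. Distributions in the transition region. \emph{J. Chem. Phys.} 58 (1973).

\bibitem{BonLePMic} J.-F. Bony, D.~Le Peutrec and L.~Michel. Eyring--Kramers law for Fokker--Planck type differential operators. arXiv:2201.01660.

\bibitem{Bur08} T.~W. Burkhardt. First-passage and extreme-value statistics of a particle subject to a constant force plus a random force. \emph{J. Stat. Phys.} 133 (2008). arXiv:0807.1671.

\bibitem{Cha78} D.~Chandler. Statistical mechanics of isomerization dynamics in liquids and the transition state approximation. \emph{J. Chem. Phys.} 68 (1978).

\bibitem{DaPZab96} G.~Da Prato and J.~Zabczyk. \emph{Ergodicity for Infinite Dimensional Systems}. Cambridge University Press, 1996.

\bibitem{Day82} M.~V. Day. Exponential leveling for stochastically perturbed dynamical systems. \emph{SIAM J. Math. Anal.} 13 (1982).

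\bibitem{DiGLelLePNec19} G.~Di Ges\`u, T.~Leli\`evre, D.~Le Peutrec and B.~Nectoux. Sharp asymptotics of the first exit point density. \emph{Ann. PDE} 5 (2019).

\bibitem{FreWen12} M.~I. Freidlin and A.~D. Wentzell. \emph{Random Perturbations of Dynamical Systems}, third edition. Springer, 2012.

\bibitem{GueImb23} J.~Guerand and C.~Imbert. Log-transform and the weak Harnack inequality for kinetic Fokker--Planck equations. \emph{J. Inst. Math. Jussieu} 22 (2023).

\bibitem{GuiNecWu24} A.~Guillin, B.~Nectoux and L.~Wu. Quasi-stationary distribution for strongly Feller Markov processes by Lyapunov functions and applications to hypoelliptic Hamiltonian systems. \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{GuiWan12} A.~Guillin and F.-Y. Wang. Degenerate Fokker--Planck equations: Bismut formula, gradient estimate and Harnack inequality. \emph{J. Differential Equations} 253 (2012).

\bibitem{HanTalBor90} P.~H\"anggi, P.~Talkner and M.~Borkovec. Reaction-rate theory: fifty years after Kramers. \emph{Rev. Mod. Phys.} 62 (1990), 251--341.

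\bibitem{HelNie06} B.~Helffer and F.~Nier. Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach: the case with boundary. \emph{M\'em. Soc. Math. Fr.} 105 (2006).

\bibitem{HerHitSjo11} F.~H\'erau, M.~Hitrik and J.~Sj\"ostrand. Tunnel effect and symmetries for Kramers--Fokker--Planck type operators. \emph{J. Inst. Math. Jussieu} 10 (2011).

\bibitem{Kra40} H.~A. Kramers. Brownian motion in a field of force and the diffusion model of chemical reactions. \emph{Physica} 7 (1940).

\bibitem{LeeRamSeo} S.~Lee, M.~Ramil and I.~Seo. Eyring--Kramers law for the underdamped Langevin process. arXiv:2503.12610.

\bibitem{LelLePNec} T.~Leli\`evre, D.~Le Peutrec and B.~Nectoux. Eyring--Kramers exit rates for the overdamped Langevin dynamics: the case with saddle points on the boundary. arXiv:2207.09284.

\bibitem{LelRamRey:kfp} T.~Leli\`evre, M.~Ramil and J.~Reygner. A probabilistic study of the kinetic Fokker--Planck equation in cylindrical domains. \emph{J. Evol. Equ.} 22 (2022).

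\bibitem{LelRamRey:qsd} T.~Leli\`evre, M.~Ramil and J.~Reygner. Quasi-stationary distribution for the Langevin process in cylindrical domains, part I: existence, uniqueness and long-time convergence. \emph{Stochastic Process. Appl.} 144 (2022). arXiv:2101.11999.

\bibitem{LelRamRey:hill} T.~Leli\`evre, M.~Ramil and J.~Reygner. Estimation of statistics of transitions and Hill relation for Langevin dynamics. arXiv preprint, June 2022.

\bibitem{LelRouSto10} T.~Leli\`evre, M.~Rousset and G.~Stoltz. \emph{Free Energy Computations: A Mathematical Perspective}. Imperial College Press, 2010.

\bibitem{LePMicNec:1} D.~Le Peutrec, L.~Michel and B.~Nectoux. Exit time and principal eigenvalue of non-reversible elliptic diffusions. arXiv:2303.06971.

\bibitem{LePMicNec:2} D.~Le Peutrec, L.~Michel and B.~Nectoux. Eyring--Kramers formula for the mean exit time of non-Gibbsian elliptic processes: the non characteristic boundary case. arXiv:2509.17678.

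\bibitem{LePNec21} D.~Le Peutrec and B.~Nectoux. Small eigenvalues of the Witten Laplacian with Dirichlet boundary conditions: the case with critical points on the boundary. arXiv:1907.07517.

\bibitem{Mos61} J.~Moser. On Harnack's theorem for elliptic differential equations. \emph{Comm. Pure Appl. Math.} 14 (1961).

\bibitem{Nie18} F.~Nier. Boundary conditions and subelliptic estimates for geometric Kramers--Fokker--Planck operators on manifolds with boundaries. \emph{Mem. Amer. Math. Soc.} 252 (2018).

\bibitem{Pit96} V.~I. Piterbarg. \emph{Asymptotic Methods in the Theory of Gaussian Processes and Fields}. American Mathematical Society, 1996.

\bibitem{Ram26} M.~Ramil. Fundamentals of potential theory for a hypoelliptic process. arXiv:2610.21781.

\bibitem{SorVot00} M.~R. S{\o}rensen and A.~F. Voter. Temperature-accelerated dynamics for simulation of infrequent events. \emph{J. Chem. Phys.} 112 (2000).

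\bibitem{Vin57} G.~H. Vineyard. Frequency factors and isotope effects in solid state rate processes. \emph{J. Phys. Chem. Solids} 3 (1957).

\bibitem{Vot07} A.~F. Voter. Introduction to the kinetic Monte Carlo method. In \emph{Radiation Effects in Solids}, Springer, 2007.

\end{thebibliography}

\end{document}
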